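\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\A}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\n}{\mathbf n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Epsilon-regularity for the mean-convex\\ horizontal mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
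We show that a mean-convex horizontal mean curvature flow in a Carnot group is intrinsically $C^{1,\alpha}$ wherever it is close to a static vertical hyperplane. In the Heisenberg groups $\He^n$, including $\He^1$, it is smooth there. As a consequence, the arrival time in $\He^n$ is $C^\infty$ on an open set of full measure. The proof adapts the viscosity approach to Brakke's theorem and uses no monotonicity formula.
\end{abstract}

\section{Introduction}

This paper establishes a Brakke-type theorem for the horizontal mean curvature flow in a Carnot group $\G$. In this flow a hypersurface moves along its horizontal normal, with speed equal to its horizontal mean curvature. We consider mean-convex flows. These are described by a function $u$ whose level sets $\{u=t\}$ are the evolving hypersurfaces and which solves
\begin{equation}\label{eq:main}
-|\nabla u|\,\operatorname{div}\frac{\nabla u}{|\nabla u|}=1,
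\end{equation}
where $\nabla$ and $\operatorname{div}$ are the horizontal gradient and divergence.

We call \emph{arrival time} a locally Lipschitz viscosity solution of \eqref{eq:main} which is also a supersolution in the sense of distributions (Definition \ref{def:at}). The usual elliptic regularization produces one in every strictly mean-convex domain (Proposition \ref{prop:exist}).

Our main result is the following; the precise versions are Theorems \ref{thm:C1} and \ref{thm:smooth}. Here $d$ is the Carnot--Carath\'eodory distance, $\pi$ is the projection onto the first layer and $\ell_\nu=\ip{\pi(\cdot)}{\nu}$.

\begin{theorem}[$\eps$-regularity]\label{thm:intro}
Let $u$ be an arrival time in $B_1\subset\G$ and let $\nu$ be a horizontal unit vector. Assume that:
\begin{enumerate}
\item $|u(p)-u(p')|\le L\,d(p,p')^2$ whenever $\pi(p)=\pi(p')$;
\item $u>1$ on $\{\ell_\nu<-\eps\}$ and $u<-1$ on $\{\ell_\nu>\eps\}$.
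\end{enumerate}
If $\alpha\in(0,1)$ and $\eps$ is small depending on $\G$, $L$ and $\alpha$, then the level sets $\{u=t\}$ with $|t|<1/2$ are intrinsically $C^{1,\alpha}$ in $B_{1/2}$. If $\G=\He^n$ with $n\ge1$, then $u$ is $C^\infty$ and $\nabla u\ne0$ in $B_{1/2}\cap\{|u|<1/2\}$.
\end{theorem}

The second assumption says that, for $|t|\le1$, the flow is trapped near a vertical hyperplane. The first one is invariant under parabolic scaling, and every arrival time satisfies it locally with some $L$. No density assumption is made, because mean convexity provides multiplicity one. The theorem applies around almost every point, and we obtain the following.

\begin{corollary}[Partial regularity]\label{cor:ae}
Let $u$ be an arrival time in an open set $\Omega\subset\G$. There is an open set $\mathcal R\subset\Omega$ of full measure in which the level sets of $u$ are intrinsically $C^{1,\alpha}$ for all $\alpha<1$. It contains every point where $u$ is differentiable and $\nabla u\neq0$. If $\G=\He^n$ with $n\ge1$, then $u\in C^\infty(\mathcal R)$, and almost every level set is a smooth hypersurface outside a relatively closed set of zero $2n$-dimensional Euclidean measure.
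\end{corollary}

We follow the strategy by which Gasparetto \cite{G} proved $\eps$-regularity for Brakke flows with boundary, and which builds on work of Savin \cite{S07,S17} and Wang \cite{W}. The space-time track of the flow satisfies a maximum principle. A measure estimate then shows that a point near the top of the slab forces almost a whole sheet near the top, and likewise at the bottom. Two such sheets are incompatible with multiplicity one. This gives the compactness needed for an \emph{improvement of flatness} (Theorem \ref{thm:iof}).

Two tools of \cite{G} are missing here. The first is Huisken's monotonicity formula. We replace it by one-sided minimization, as in White's theory of mean-convex flows \cite{Wh}. The second is a measure estimate for subelliptic equations in non-divergence form. Our way around it is the main new point. The projection of the flow to the first layer is a \emph{Euclidean} subsolution, so the Euclidean estimate applies to it. The first assumption of Theorem \ref{thm:intro} then lifts this information back to $\G$, at the price of a time lag. The lag is harmless because the flow is monotone in time.

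The case of $\He^1$ is special, since the linearization at a vertical plane is not hypoelliptic. Indeed, smoothness fails for static surfaces. In the coordinates of Section \ref{sec:smooth}, the sets $\{x<\eps g(\tau-xy)\}$ with $g$ Lipschitz have constant horizontal normal near the origin, but are no smoother than $g$; compare \cite[Proposition 3.7]{M}. For an arrival time the speed is positive. At a finer scale this turns the linearization into the Kolmogorov operator. Non-vanishing curvature restores H\"ormander's condition in a similar way for the Levi equation, in the work of Citti, Lanconelli and Montanari \cite{CLM}.

In Euclidean space, partial regularity goes back to Brakke \cite{B}; see also \cite{ES4,KT} and, for mean-convex flows, \cite{Wh}. The horizontal flow appears in the model of the visual cortex of Citti and Sarti \cite{CS}. Its weak solutions were studied in \cite{CC,DDR,FLM}. Recently, the mean-convex flow in $\He^1$ was studied by Riemannian approximation in \cite{BFF}, and a semi-discrete scheme in \cite{CNP}. Smoothness is known for graphs over a group in its product with $\R$ \cite{CCM15}, and for Lipschitz minimal intrinsic graphs in $\He^n$, $n\geq2$, obtained by vanishing viscosity \cite{CCM10}. To our knowledge, no $\eps$-regularity or partial regularity theorem was available for the level set flow in any non-abelian Carnot group. We do not treat flows that are not mean-convex, and we do not address uniqueness.

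\subsection{Structure of the paper}
Section \ref{sec:prel} contains the notation and the definition of arrival time. In Section \ref{sec:prop} we prove the maximum principle and the multiplicity one property. The improvement of flatness is proved in Section \ref{sec:iof}, using a Harnack inequality whose proof occupies Section \ref{sec:harnack}. Section \ref{sec:C1} gives the $C^{1,\alpha}$ regularity, and Section \ref{sec:smooth} the smoothness in $\He^n$. Two auxiliary proofs are placed in the appendices.

\section{Preliminaries, notation and definitions}\label{sec:prel}

\subsection{Carnot groups}
Let $\G$ be a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$, where $V_1$ carries a scalar product and $m=\dim V_1\ge2$. We identify $\G$ with its Lie algebra. The words \emph{smooth}, \emph{Lipschitz} and \emph{differentiable} refer to the resulting Euclidean structure. We write $\delta_r$ for the dilations, $\|p\|=d(0,p)$, and $B_r(p)$ for the open balls of $d$, with $B_r=B_r(0)$. The map $\pi:\G\to V_1$ is a homomorphism with $|\pi(p)|\le\|p\|$, and $\G'$ denotes its kernel.

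For $e\in V_1$, let $X_e$ be the corresponding left-invariant field. We set $\ip{\nabla\phi}{e}=X_e\phi$, we let $D^2_H\phi$ be the symmetric form with $D_H^2\phi(e,e)=X_e^2\phi$, and we put
\[
\A_\eta\phi=\operatorname{tr}D_H^2\phi-D_H^2\phi(\eta,\eta)\qquad(\eta\in V_1).
\]
We call $\eta$ \emph{admissible for $\phi$ at $p$} if $|\eta|\le1$, and $\eta=\nabla\phi(p)/|\nabla\phi(p)|$ in case $\nabla\phi(p)\neq0$. In that case we write $\A\phi$; it is the trace of $D_H^2\phi$ on $\nabla\phi^\perp$. If $\phi$ factors through $\pi$, then $\nabla\phi$ and $D_H^2\phi$ are its Euclidean gradient and Hessian.

For a unit vector $\nu\in V_1$, let $W_\nu=\{\ell_\nu=0\}$ and $z_\nu(p)=\pi(p)-\ell_\nu(p)\nu$. Every $p$ can be written uniquely as $w\exp(s\nu)$ with $w\in W_\nu$ and $s=\ell_\nu(p)$. In these coordinates $X_\nu=\de_s$ and the Haar measure is $dw\,ds$.

\subsection{Arrival times}
\begin{definition}\label{def:at}
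A locally Lipschitz function $u$ on an open set $\Omega\subset\G$ is an \emph{arrival time} if the following hold.
\begin{enumerate}
\item[(a)] If $\phi$ is smooth and $u-\phi$ has a local maximum (resp.\ minimum) at $p$, then $-\A_\eta\phi(p)\le1$ (resp.\ $\ge1$) for some $\eta$ admissible for $\phi$ at $p$.
\item[(b)] There is a measurable $\n:\Omega\to V_1$ with $|\n|\le1$ and $\ip{\n}{\nabla u}=|\nabla u|$ a.e., such that
\[
\int\ip{\n}{\nabla\phi}\ge\int\frac{\phi}{|\nabla u|}
\]
for every non-negative Lipschitz $\phi$ with compact support in $\Omega$.
\end{enumerate}
\end{definition}

By (a), $u$ has no local minima. By (b), $\nabla u\ne0$ almost everywhere.

A bounded set $\Omega=\{\gamma>0\}$, with $\gamma$ smooth and $D\gamma\neq0$ on $\de\Omega$, is \emph{strictly mean-convex} if $\A_\eta\gamma(p)<0$ for all $p\in\de\Omega$ and all $\eta$ admissible for $\gamma$ at $p$. Where $\nabla\gamma\neq0$, this means that the horizontal mean curvature is positive. In step two the curves $s\mapsto p\exp(se)$ are straight lines, so all smooth uniformly convex domains are examples.

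\begin{proposition}[Existence]\label{prop:exist}
In every strictly mean-convex $\Omega$ there is an arrival time which is Lipschitz on $\overline\Omega$ and vanishes on $\de\Omega$.
\end{proposition}
The proof is in Appendix \ref{app:exist}.

We say that $u$ is \emph{$L$-pinched} if it satisfies the first assumption of Theorem \ref{thm:intro}. We say that it is \emph{$(\eps,\nu)$-flat} if it satisfies the second one in $B_1$.

\begin{remark}\label{rk:scaling}
Every arrival time is pinched on small balls, because the Euclidean norm of a small $g\in\G'$ is at most $C\|g\|^2$. The rescaling
\[
u_{p,r}(g)=r^{-2}\big(u(p\,\delta_rg)-u(p)\big)
\]
preserves arrival times and the constant $L$.

If $u$ is $(\eps,\nu)$-flat, then it is $(\eps+|\nu-\nu'|,\nu')$-flat. If moreover $u(0)=0$ and $r\le1$, then $u_{0,r}$ is $(\eps/r,\nu)$-flat. If $u$ is both $(\eps,\nu)$-flat and $(\eps,\nu')$-flat, then $|\nu-\nu'|\le4\eps$, as one sees by evaluating $u$ at $\exp\frac{\nu'-\nu}{2|\nu'-\nu|}$.
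\end{remark}

\subsection{Model operators}\label{sub:model}
By a \emph{model operator} we mean the heat operator of a Carnot group, possibly abelian, or the Kolmogorov operator $\de_t+y\de_\tau-\de_y^2$. It has the form $\Lc=Z_0-\sum_{j\ge1}Z_j^2$ and satisfies H\"ormander's condition. It is left-invariant for a polynomial group law and homogeneous of degree two for the associated dilations $\delta_r$. There is a coordinate $y$ with $Z_1y=1$ and $Z_jy=0$ for $j\neq1$, so that $\Lc(1-y^2)=2$.

Write the space-time variable as $\xi=(y,\xi')$ and set
\[
\varrho_\pm=a_0-|\xi'|^2\mp y,\qquad\varrho=\min\{\varrho_+,\varrho_-\},\qquad\D=\{\varrho>0\}.
\]
Here $a_0\in(0,1)$ is any number so small that $|Z_1\varrho_\pm|\ge1/2$ on $\overline\D$.

\begin{lemma}\label{lem:linear}
For every $f\in C(\de\D)$ there is $h\in C^\infty(\D)\cap C(\overline\D)$ with $\Lc h=0$ in $\D$ and $h=f$ on $\de\D$. An upper semicontinuous viscosity subsolution lying below $f$ on $\de\D$ lies below $h$, and similarly for supersolutions. Every bounded solution in $\D$ satisfies $|D^kh|\le C_k\varrho^{-N_k}\sup|h|$.
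\end{lemma}
\begin{proof}
Each point of $\de\D$ has an exterior ball with non-characteristic normal. So existence is Bony's theorem \cite[Th\'eor\`eme 5.2]{Bo}, applied to the equation for $h/(1-y^2)$. For the comparison, a subsolution minus $h+\lambda(1-y^2)$ has no interior maximum if $\lambda>0$. The estimates follow from hypoellipticity \cite{H} by translation and dilation.
\end{proof}

\section{Properties of arrival times}\label{sec:prop}

\subsection{Maximum principle}
To an arrival time we associate the relatively closed sets
\[
K^+=\{(p,t):u(p)\ge t\},\qquad K^-=\{(p,t):u(p)\le t\}.
\]

\begin{proposition}[Maximum principle]\label{prop:max}
Let $K$ be $K^+$ or $K^-$ and let $\Phi$ be smooth. If the restriction of $\Phi$ to $K\cap\{t\le t_0\}$ has a local maximum at $(p_0,t_0)$ and $\nabla\Phi(p_0,t_0)\neq0$, then $\A\Phi\le\de_t\Phi$ at $(p_0,t_0)$.
\end{proposition}
\begin{proof}
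\textbf{Step 1.} Suppose first that the maximum is a local one on all of $K=K^\pm$. Since $\nabla\Phi\neq0$, we have $u(p_0)=t_0$. Let $\eta=\nabla\Phi/|\nabla\Phi|$. As $u$ is Lipschitz, $(p_0\exp(s\eta),t_0\mp Cs)\in K^\pm$ for small $s>0$. Hence $\pm\de_t\Phi\ge|\nabla\Phi|/C>0$.

The equation $\Phi(p,\phi(p))=\Phi(p_0,t_0)$ therefore defines a smooth $\phi$ near $p_0$. It touches $u$ from above if $K=K^+$, and from below if $K=K^-$. At $p_0$ we have $\nabla\phi=-\nabla\Phi/\de_t\Phi$. Differentiating twice in the directions orthogonal to this vector gives $-\A\phi=\A\Phi/\de_t\Phi$. In both cases Definition \ref{def:at}(a) gives the claim.

\textbf{Step 2.} In general we may assume that the maximum is strict. The point $(p_0,t_0)$ is a limit of points of $K\cap\{t<t_0\}$. This is clear for $K^+$, and it holds for $K^-$ because $u$ has no local minima. Thus $\Phi-\lambda/(t_0-t)$ has local maxima on $K\cap\{t<t_0\}$ which converge to $(p_0,t_0)$ as $\lambda\searrow0$. Apply Step 1 there and pass to the limit.
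\end{proof}

\subsection{Multiplicity one}
\begin{lemma}\label{lem:sheet}
Let $u$ be an arrival time in $B_1$, let $t_1<t_2$ and $0<\eps\le1/8$. Assume that $u\ge t_2$ on $\{\ell_\nu<-\eps\}$ and $u\le t_1$ on $\{\ell_\nu>\eps\}$. Let $E$ be the set of $w\in W_\nu\cap B_{1/4}$ for which there are $s_1<s_2$ in $[-\eps,\eps]$ with
\[
u(w\exp(s_1\nu))\le t_1,\qquad u(w\exp(s_2\nu))\ge t_2.
\]
Then $|E|\le C\eps$, with $C$ depending only on $\G$.
\end{lemma}
\begin{proof}
Let $U$ be the truncation of $(u-t_1)/(t_2-t_1)$ between $0$ and $1$. Then $\ip{\n}{\nabla U}=|\nabla U|$ a.e. Take $\chi\in C_c^\infty(W_\nu\cap B_{1/2};[0,1])$ equal to $1$ on $B_{1/4}$. Let $\zeta(s)$ be $1$ for $s\le\eps$, $0$ for $s\ge2\eps$, and linear in between. Put $\phi=\chi(w)\zeta(s)$.

The function $\phi(1-U)$ is supported in $\{-\eps\le s\le2\eps\}$. Using it in Definition \ref{def:at}(b), we get
\[
\int\phi|\nabla U|\le\int(1-U)|\nabla\phi|\le\int_{W_\nu}\chi+C\eps.
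\]
The variation of $s\mapsto U(w\exp(s\nu))$ on $[-\eps,\eps]$ is at least $1$ for every $w\in W_\nu\cap B_{1/2}$, and at least $3$ for $w\in E$. So the left-hand side is at least $\int_{W_\nu}\chi+2|E|$.
\end{proof}

\section{Improvement of flatness}\label{sec:iof}

The goal of this section is the following statement.

\begin{theorem}[Improvement of flatness]\label{thm:iof}
For every $\alpha\in(0,1)$ and $L>0$ there are $\eps_0,\theta_0>0$ as follows. Let $u$ be an $L$-pinched arrival time in $B_1$ with $u(0)=0$, which is $(\eps,\nu)$-flat for some $0<\eps\le\eps_0$. Then $u_{0,\theta}$ is $(\theta^\alpha\eps,\nu')$-flat for some $\theta\in[\theta_0,1/2]$ and some unit vector $\nu'$.
\end{theorem}

We argue by contradiction and compactness. The compactness comes from the next proposition, which is proved in Section \ref{sec:harnack}. It says that the flow cannot be close to its top at one time and close to its bottom at a suitably earlier time.

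\begin{proposition}[Harnack inequality]\label{prop:harnack}
There are $\kappa,\eps_1\in(0,1)$, depending only on $\G$, as follows. Let $u$ be an $L$-pinched arrival time in $B_1$, and let $T=8L+2$, $\ell=\ell_\nu$ and $\eps\le\eps_1$. Assume that $u>0$ on $\{\ell<-\eps\}$ and $u<-T$ on $\{\ell>\eps\}$. Let $-\eps\le c^-<c^+\le\eps$ and $\omega=(c^+-c^-)/3$. Then the following cannot both hold:
\begin{enumerate}
\item[(i)] $\ell\le c^++\kappa\omega$ on $\{u>-1\}$, and $\ell\ge c^+-\kappa\omega$ at some point of $B_\kappa\cap\{u>-\kappa^2\}$;
\item[(ii)] $\ell\ge c^--\kappa\omega$ on $\{u\le-T\}$, and $\ell\le c^-+\kappa\omega$ at some point of $B_\kappa\cap\{u<-T\}$.
\end{enumerate}
\end{proposition}

\subsection{Preliminaries to the proof of Theorem \ref{thm:iof}}
Suppose the theorem is false. Then there are $L$-pinched, $(\eps_k,\nu_k)$-flat arrival times $u_k$, with $u_k(0)=0$ and $\eps_k\searrow0$, for which the conclusion fails for all $\theta\in[1/k,1/2]$. We may assume that $\nu_k\to\nu$. Write $\ell_k=\ell_{\nu_k}$ and $W=W_\nu$.

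We use half-relaxed limits in the spirit of \cite{BP}. Passing to a subsequence, the compact sets
\[
A_k^\pm=\big\{(p,t,h)\in\overline{B_{3/4}}\times[-\tfrac34,\tfrac34]\times[-2,2]:\ \pm(u_k(p)-t)\ge0,\ \ \ell_k(p)=\eps_kh\big\}
\]
converge in the Hausdorff distance to sets $A^\pm\subset W\times\R\times\R$. On $O=(W\cap B_{1/2})\times(-\frac12,\frac12)$ define
\[
v^+(w,t)=\max\{h:(w,t,h)\in A^+\},\qquad v^-(w,t)=\min\{h:(w,t,h)\in A^-\}.
\]
Given $(w,t)\in O$, choose $w_k\to w$ with $\ell_k(w_k)=0$. The segment $\{w_k\exp(s\nu_k):|s|\le\eps_k\}$ contains a point where $u_k=t$. Together with flatness, this shows that $v^\pm$ are well defined and
\[
-1\le v^-\le v^+\le1,\qquad v^-(0,0)\le0\le v^+(0,0).
\]
The function $v^+$ is upper semicontinuous, $v^-$ is lower semicontinuous, and both are non-increasing in $t$. Since $\ell_k(pg)=\ell_k(p)$ for $g\in\G'$, pinching gives
\begin{equation}\label{eq:pinch}
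v^+(w,t)\le v^+(wg,t-L\|g\|^2)\qquad(g\in\G')
\end{equation}
whenever both points lie in $O$.

\begin{lemma}[Absence of gaps]\label{lem:gap}
If $(w,t),(w,t')\in O$ and $t'<t$, then $v^+(w,t)\le v^-(w,t')$.
\end{lemma}
\begin{proof}
By monotonicity, it suffices to show that $v^+(w,t_0)=v^-(w,t_0)$ whenever $v^-(w,\cdot)$ is continuous at $t_0$. Let $h^\pm=v^\pm(w,t_0)$ and suppose that $\bar\omega=(h^+-h^-)/3>0$. By semicontinuity, and by the continuity in $t$, we can fix $r>0$ so small that
\[
v^+<h^++\kappa\bar\omega\quad\text{and}\quad v^->h^--\kappa\bar\omega
\]
on the set $(W\cap\overline{B_r(w)})\times[t_0-(T+1)r^2,t_0]\subset O$, and
\[
v^-(w,t_0-(T+1)r^2)<h^-+\kappa\bar\omega.
\]
Take $w_k\to w$ with $\ell_k(w_k)=0$. Consider $r^{-2}(u_k(w_k\delta_r\,\cdot)-t_0)$, with $\eps=\eps_k/r$ and $c^\pm=h^\pm\eps$. For large $k$ it satisfies the hypotheses of Proposition \ref{prop:harnack}.

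The bounds in (i) and (ii) hold for large $k$. Otherwise a limit of offending points would contradict the strict bounds on $v^\pm$. The point required in (i) is obtained by approximating $(w,t_0,h^+)$ by points of $A_k^+$. The point required in (ii) is obtained by approximating $(w,t_1,v^-(w,t_1))$, where $t_1=t_0-(T+1)r^2$, by points of $A^-_k$. This contradicts the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iof}}
Let $X_2,\dots,X_m$ correspond to an orthonormal basis of $\nu^\perp\subset V_1$. They generate a subgroup $W'\subset W$, which is a Carnot group and may be smaller than $W$. Let $\Lc=\de_t-\sum_{j\ge2}X_j^2$ be its heat operator.

\begin{lemma}\label{lem:visc}
For every coset $wW'\subset W$, the restriction of $v^+$ to $O\cap(wW'\times\R)$ is a viscosity subsolution of $\Lc v=0$. The restriction of $v^-$ is a supersolution.
\end{lemma}
\begin{proof}
Let $\psi$ be smooth on $\G\times\R$, and let $v^+-\psi$ have a strict local maximum in $O$ at $(w_0,t_0)$. By the convergence of $A_k^+$, the function $\Phi_k=\ell_k-\eps_k\psi$ has a local maximum on $\{u_k(p)\ge t\}$ at points converging to $(w_0,t_0)$. At these points $\nabla\Phi_k\to\nu$, and Proposition \ref{prop:max} gives
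\[
\de_t\psi\le\operatorname{tr}_{\nabla\Phi_k^\perp}D_H^2\psi.
\]
Hence $\Lc\psi(w_0,t_0)\le0$. The same then holds for non-strict maxima.

Suppose now that the maximum is a strict one along $w_0W'\times\R$ only. The cosets of $W'$ foliate $W$. So near $w_0$ there is a smooth $\chi\ge0$ on $W$ which is constant on the leaves and vanishes only on the leaf of $w_0$. The function $v^+-\psi-N\chi$ has local maxima converging to $(w_0,t_0)$ as $N\to\infty$. Since $X_j\chi=0$ for $j\geq2$, we again get $\Lc\psi(w_0,t_0)\le0$.

The argument for $v^-$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:expansion}
Near the origin $v^+=v^-=:v$, and there are $q\in\nu^\perp$ and $C$ such that
\[
|v(w,t)-\ip{q}{\pi(w)}|\le C(\|w\|^2+|t|).
\]
\end{lemma}
\begin{proof}
Take a small domain $\D\subset W'\times\R$ as in Section \ref{sub:model}. Fix $(w,t)$ near the origin and set $V^\pm(w',t')=v^\pm(ww',t+t')$. For small $\lambda>0$, Lemma \ref{lem:gap} gives $V^+\le V^-(\cdot,\cdot-\lambda)$ on $\overline\D$. The left-hand side is upper semicontinuous and the right-hand side is lower semicontinuous. So on $\de\D$ some continuous $f$ lies between them.

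Let $h$ be the solution with boundary values $f$. Then $|h|\le1$. By Lemmas \ref{lem:linear} and \ref{lem:visc}, $V^+\le h\le V^-(\cdot,\cdot-\lambda)$ in $\D$. Therefore, near the origin,
\[
h(\cdot,\cdot+\lambda)\le V^-\le V^+\le h.
\]
Let $\lambda\searrow0$ and use the interior estimates for $h$. We find that $V^+=V^-$ is smooth near the origin, with bounds independent of $(w,t)$.

In particular $v^+=v^-$ and $|\de_tv|\le C$ near the origin. Then \eqref{eq:pinch}, used with $g$ and $g^{-1}$, gives $|v(wg,t)-v(w,t)|\le C\|g\|^2$ for small $g\in\G'$. Every $w\in W$ equals $\exp(\pi(w))g$, with $\exp(\pi(w))\in W'$, $g\in\G'$ and $\|g\|\le2\|w\|$. Since $v(0,0)=0$, the claim follows from Taylor's formula on $W'\times\R$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm:iof}]
Fix $\theta\le1/4$ so small that the expansion holds for $\|w\|\le\theta$ and $|t|\le\theta^2$, that $|q|\theta\le1$, and that $2C\theta^2<\theta^{1+\alpha}$. Set
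\[
\nu_k'=\frac{\nu_k-\eps_kq}{|\nu_k-\eps_kq|}.
\]
Suppose that, for infinitely many $k$, some $p_k\in B_\theta$ satisfies $u_k(p_k)\ge-\theta^2$ and $\ell_{\nu_k'}(p_k)>\theta^{1+\alpha}\eps_k$. Then $(p_k,-\theta^2,\ell_k(p_k)/\eps_k)\in A_k^+$. A limit point $w$ of $(p_k)$ satisfies $v(w,-\theta^2)-\ip q{\pi(w)}\ge\theta^{1+\alpha}$, which is impossible.

Likewise, for large $k$ we have $\ell_{\nu_k'}\ge-\theta^{1+\alpha}\eps_k$ on $B_\theta\cap\{u_k\le\theta^2\}$. So $(u_k)_{0,\theta}$ is $(\theta^\alpha\eps_k,\nu_k')$-flat for large $k$, contrary to the choice of $u_k$.
\end{proof}

\section{Harnack inequality: proof of Proposition \ref{prop:harnack}}\label{sec:harnack}

We first recall the Euclidean measure estimate. For a symmetric matrix $N$, let $\mathcal M^+(N)$ be twice the sum of its positive eigenvalues plus half the sum of its negative ones. Let $D_r$ be the ball of radius $r$ about the origin in $\R^{m-1}$, and let $\mathcal P=\{(z,t):|z|^2<-t<1\}$. In this section, touching is understood in a backward neighborhood of the point.

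\begin{lemma}[{\cite[Lemma 4.3]{W}, in the form of \cite[Lemma 6.2]{G}}]\label{lem:wang}
There is $\delta_0>0$ such that for every $\mu\in(0,1)$ there are $\eta',r'>0$ as follows. Let $g\le1$ be upper semicontinuous in $D_1\times(-1,0)$. Assume that $\de_t\phi\le\mathcal M^+(D^2\phi)$ at each point where a smooth $\phi$ touches $g$ from above and $|D\phi|,|D^2\phi|\le\delta_0$. If $g\ge1-\eta'$ at some point of $D_{r'}\times(-r'^2,0)$, then
\[
|\{g\ge1-\mu\}\cap\mathcal P|\ge(1-\mu)|\mathcal P|.
\]
\end{lemma}

We apply it to the projection of the flow. We identify $\nu^\perp$ with $\R^{m-1}$ and write $\ell=\ell_\nu$, $z=z_\nu$.

\begin{lemma}[Projected measure estimate]\label{lem:measure}
There are $\sigma,\kappa,\omega_0\in(0,1/8)$, depending only on $\G$, as follows. Let $K\subset B_1\times(-1,0]$ be relatively closed and satisfy the conclusion of Proposition \ref{prop:max}. Let $c\in\R$ and $0<\omega\le\omega_0$. Assume that $\ell\le c+\kappa\omega$ on $K$, and that $\ell\ge c-\kappa\omega$ at some point of $K\cap(B_\kappa\times(-\kappa^2,0))$. Then the set
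\[
S=D_\sigma\cap\{z(p):(p,t)\in K\text{ for some }t,\ \ \ell(p)\ge c-\omega\}
\]
has measure at least $\frac34|D_\sigma|$.
\end{lemma}
\begin{proof}
Fix $\mu<1/2$ so small that the projection to $D_1$ of any subset of $\mathcal P$ of measure at least $(1-\mu)|\mathcal P|$ has measure at least $\frac34|D_1|$. Let $\eta',r'$ be the corresponding constants. Let $\chi:\G\to[0,1]$ be smooth, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. Let $C_0$ bound the traces of $D_H^2\chi$ on hyperplanes. Choose $\sigma<1/8$ with $C_0\sigma^2\le\eta'/2$, and then $\kappa<\min\{\eta'/4,r'\sigma,1/8\}$.

Define $f(z,t)$ as the larger of $-1/2$ and
\[
\sup\Big\{\frac{\ell(p)-c}{\omega}-\chi(p):\ p\in\overline{B_{3/4}},\ (p,t)\in K,\ z(p)=z\Big\}.
\]
Then $f$ is upper semicontinuous and $f\le\kappa$. Where $f>-1/2$, the supremum is attained in $B_{1/2}$.

Let $\phi$ touch $f$ from above at $(z_0,t_0)$, with $|D\phi|\le\delta_0/\sigma$ there. We claim that
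\begin{equation}\label{eq:pucci}
\de_t\phi\le\mathcal M^+(D^2\phi)+C_0\qquad\text{at }(z_0,t_0).
\end{equation}
If $f(z_0,t_0)=-1/2$, then $\de_t\phi\le0$ and $D^2\phi\ge0$, and \eqref{eq:pucci} holds. Otherwise let $p_0$ attain the supremum. The function
\[
\Phi(p,t)=\ell(p)-\omega\chi(p)-\omega\phi(z(p),t)
\]
has a local maximum on $K\cap\{t\le t_0\}$ at $(p_0,t_0)$. If $\omega_0$ is small, then $\nabla\Phi$ is close to $\nu$ at this point. The trace of $D_H^2(\phi\circ z)$ on $\nabla\Phi^\perp$ then equals $\operatorname{tr}(N D^2\phi)$ for a symmetric $N$ with eigenvalues in $[1/2,1]$. So \eqref{eq:pucci} follows from $\A\Phi\le\de_t\Phi$.

By \eqref{eq:pucci}, the function
\[
g(z,t)=1-\kappa+f(\sigma z,\sigma^2t)-C_0\sigma^2(t+1)
\]
satisfies the differential inequality of Lemma \ref{lem:wang}, and $g\le1$. By assumption, $g\ge1-2\kappa-C_0\sigma^2\ge1-\eta'$ somewhere in $D_{r'}\times(-r'^2,0)$. Finally, $g(z,t)\ge1-\mu$ implies $f(\sigma z,\sigma^2t)>-1/2$, and hence $\sigma z\in S$. Lemma \ref{lem:wang} concludes the proof.
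\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harnack}]
Take $\kappa$ from Lemma \ref{lem:measure} and $\eps_1\le\omega_0$. Suppose that (i) and (ii) hold. Apply the lemma to $\{u(p)\ge t\}$ with $c=c^+$. Apply it also to $\{u(p)\le t-T\}$, with $-\nu$ in place of $\nu$ and $c=-c^-$. We obtain a set $S\subset D_\sigma$ with $|S|\ge\frac12|D_\sigma|$, such that each $z\in S$ is the projection of two points $p_1,p_2\in B_1$ with
\[
u(p_1)\le-T,\qquad u(p_2)>-1,\qquad \ell(p_1)\le c^-+\omega<c^+-\omega\le\ell(p_2).
\]
By the hypotheses on $u$, the heights $s_i=\ell(p_i)$ lie in $[-\eps,\eps]$.

Let $w$ be \emph{any} point of $W_\nu\cap B_{1/4}$ with $\pi(w)=z$. Then $w\exp(s_i\nu)$ and $p_i$ have the same image under $\pi$, and their distance is at most $2$. By pinching,
\[
u(w\exp(s_1\nu))\le-T+4L=:t_1,\qquad u(w\exp(s_2\nu))\ge-1-4L=:t_2,
\]
and $t_1<t_2$ by the choice of $T$.

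So the set $E$ of Lemma \ref{lem:sheet} contains all points $\exp(z)g$ with $z\in S$, $g\in\G'$ and $\|g\|<1/8$. Its measure is bounded below by a constant depending only on $\G$. This contradicts Lemma \ref{lem:sheet} if $\eps_1$ is small.
\end{proof}

\section{$C^{1,\alpha}$ regularity}\label{sec:C1}

Let $\rho(p,p')=d(p,p')+|u(p)-u(p')|^{1/2}$ be the parabolic distance on the space-time track. Estimate \eqref{eq:C1} below is what we mean by intrinsic $C^{1,\alpha}$ regularity.

\begin{theorem}[$C^{1,\alpha}$ regularity]\label{thm:C1}
For every $\alpha\in(0,1)$ and $L>0$ there are $\eps_2,C>0$ as follows. Let $u$ be an $L$-pinched, $(\eps,\nu)$-flat arrival time in $B_1$, with $0<\eps\le\eps_2$. Let $\Sigma=B_{1/2}\cap\{|u|<1/2\}$.

For each $p\in\Sigma$ there is a unit vector $\nu(p)$ with $|\nu(p)-\nu|\le C\eps$, such that $u_{p,r}$ is $(C\eps r^\alpha,\nu(p))$-flat for all $r\le1/2$. For $p,p'\in\Sigma$,
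\begin{equation}\label{eq:C1}
|\ell_{\nu(p)}(p^{-1}p')|\le C\eps\rho(p,p')^{1+\alpha},\qquad|\nu(p)-\nu(p')|\le C\eps\rho(p,p')^\alpha.
\end{equation}
Moreover, there is a continuous function $v:(W_\nu\cap B_{1/4})\times(-\frac12,\frac12)\to[-\eps,\eps]$ such that, for $|s|<1/4$, the numbers $u(w\exp(s\nu))-t$ and $v(w,t)-s$ have the same sign.
\end{theorem}
\begin{proof}
\textbf{Step 1: iteration.} For $p\in\Sigma$, the function $u_{p,1/2}$ is $(4\eps,\nu)$-flat. Iterating Theorem \ref{thm:iof}, we find radii $r_j$, with $r_0=1/2$ and $r_{j+1}/r_j\in[\theta_0,1/2]$, and unit vectors $\nu_j$, such that $u_{p,r_j}$ is $(4\eps(2r_j)^\alpha,\nu_j)$-flat. By Remark \ref{rk:scaling}, $|\nu_{j+1}-\nu_j|\le C\eps r_j^\alpha$. The limit $\nu(p)$ has the stated properties, again by Remark \ref{rk:scaling}.

\textbf{Step 2: proof of \eqref{eq:C1}.} If $\rho(p,p')\ge1/8$, the estimates follow from $|\nu(p)-\nu|\le C\eps$ and from $|\ell_\nu|\le\eps$ on $\Sigma$. Otherwise let $r=2\rho(p,p')$. The flatness of $u_{p,r}$ gives the first estimate. It also shows that $u_{p',r/2}$ is $(C\eps r^\alpha,\nu(p))$-flat, and Remark \ref{rk:scaling} gives the second.

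\textbf{Step 3: the graph.} By Step 1, for $p\in\Sigma$ and small $s>0$,
\[
u(p\exp(s\nu))<u(p)<u(p\exp(-s\nu)).
\]
So $s\mapsto u(w\exp(s\nu))$ crosses each level $t\in(-\frac12,\frac12)$ exactly once, at some $s=v(w,t)\in[-\eps,\eps]$. The graph of $v$ is relatively closed, so $v$ is continuous.
\end{proof}

\section{Smoothness in the Heisenberg groups}\label{sec:smooth}

\begin{theorem}[Smoothness]\label{thm:smooth}
In the setting of Theorem \ref{thm:C1}, let $\G=\He^n$ with $n\ge1$. Then $u\in C^\infty(\Sigma)$ and $\nabla u\ne0$ in $\Sigma$.
\end{theorem}

We write $\He^n=\R^n\times\R^n\times\R$, with product
\[
(x,y,\tau)(x',y',\tau')=(x+x',y+y',\tau+\tau'+x\cdot y')
\]
and orthonormal horizontal fields $\de_{x_j}$ and $\de_{y_j}+x_j\de_\tau$. The group $U(n)$ acts by isometric automorphisms, transitively on horizontal unit vectors.

Near a point $p\in\Sigma$, the rescalings $u_{p,r}$ are as flat as we wish. So we may assume that Theorem \ref{thm:C1} applies with $\nu=e_1$ and with any $\alpha<1$ we choose. The flow is then the graph $x_1=v(\xi)$, where
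\[
\xi=(z,\tau,t),\qquad z=(x_2,\dots,x_n,y_1,\dots,y_n).
\]
Since $u$ is Lipschitz and $v$ decreases in $t$, locally we have
\begin{equation}\label{eq:speed}
v(z,\tau,t)-v(z,\tau,t+h)\ge c\,h\qquad(h>0)
\end{equation}
for some $c>0$. It suffices to prove that $v$ is smooth. Indeed, the inverse function theorem then shows that $u$ is smooth, with $\de_{x_1}u=1/\de_tv\neq0$.

We shall compare $v$ with exact solutions of a model equation at every scale and sum the differences, as in the perturbative proof of the Schauder estimates \cite{XW}. The linear input is the next lemma, which is proved in Appendix \ref{app:approx}. We write $|\psi|_2=|\psi|+|D\psi|+|D^2\psi|$. Degrees of polynomials are weighted by the dilations, and $\|\xi\|$ is a homogeneous norm.

\begin{lemma}\label{lem:approx}
For each model operator $\Lc$ there is $\sigma>0$ such that the following hold.
\begin{enumerate}
\item[(i)] Let $\lambda\in(0,1)$ and $\|w\|_{C^{1/3}(\overline\D)}\le M$, and let $w^\pm$ be continuous with $|w^\pm-w|\le\lambda$. Assume that $\Lc\psi\le\lambda$ (resp.\ $\Lc\psi\ge-\lambda$) at each point of $\D$ where a smooth $\psi$ touches $w^+$ from above (resp.\ $w^-$ from below) and $|\psi|_2\le1/\lambda$. Then there is $h$ with $\Lc h=0$ and $|w-h|\le C(\Lc,M)\lambda^\sigma$ in $\D$.
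\item[(ii)] Let $\beta>0$ be non-integer and $|F|\le M$ in $\delta_{r_0}\D$. Assume that for each $r\le r_0$ there is $h_r$ with $\Lc h_r=0$ and $|F-h_r|\le Mr^\beta$ in $\delta_r\D$. Then there is a polynomial $P$ of degree less than $\beta$, with $\Lc P=0$, such that $|F-P|\le C\|\xi\|^\beta$ in $\delta_{r_0}\D$. The constant $C$ and the coefficients of $P$ are bounded in terms of $\Lc,\beta,M,r_0$.
\end{enumerate}
\end{lemma}

The lemma also applies, with uniform constants, to operators which are conjugate to $\Lc$ by polynomial maps that commute with the dilations and are uniformly bounded together with their inverses.

\subsection{The equation for the graph}
Let $E_i$ be the horizontal fields other than $\de_{x_1}$. For a function $\phi(\xi)$, let $Z_i^\phi$ be $E_i$ with $x_1$ replaced by $\phi$. Only one field is affected, and it becomes $\de_{y_1}+\phi\,\de_\tau$. Set
\[
\F[\phi]=\de_t\phi-\sum_{i,j}a^{ij}(Z^\phi\phi)\,Z_i^\phi Z_j^\phi\phi,\qquad a^{ij}(q)=\delta_{ij}-\frac{q_iq_j}{1+|q|^2}.
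\]
The horizontal tangent space to $\{x_1=\phi\}$ is spanned by the fields $E_i+q_i\de_{x_1}$, with $q=Z^\phi\phi$. The inverse of their Gram matrix is $(a^{ij}(q))$. Hence $\Phi=x_1-\phi$ satisfies $\de_t\Phi-\A\Phi=-\F[\phi]$ on the graph. By Proposition \ref{prop:max}, $v$ is a viscosity solution of $\F[v]=0$.

Let $X=(z_0,\tau_0,t_0)$ be a point in the domain of $v$, and let $p=(x_0,y_0,\tau_0)$ be the point of the graph over it. Define $q=q(X)$ by requiring that $\nu(p)$ be parallel to $(1,-q)$. We introduce the charts
\[
\Theta_X(z,\tau,t)=\begin{cases}(z_0+z,\ \tau_0+\tau+x_0\cdot y,\ t_0+t)&\text{if }n\ge2,\\ (y_0+y,\ \tau_0+\tau+v(X)y+\frac q2y^2,\ t_0+t)&\text{if }n=1.\end{cases}
\]
Put $A_X=v(X)+q\cdot z$ and $\F_X[\phi]=\F[\phi\circ\Theta_X^{-1}]\circ\Theta_X$. If $n\ge2$, then $\F_X[v(X)+\phi]=\F[\phi]$ by left invariance. If $n=1$, then
\begin{equation}\label{eq:H1}
\F_X[A_X+\phi]=\de_t\phi-a(q+Y\phi)\,Y^2\phi,\qquad Y=\de_y+\phi\,\de_\tau,\quad a(q)=\frac1{1+q^2}.
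\end{equation}

For $\varpi\in[2,3]$, we use the dilations $\delta_r\xi=(rz,r^\varpi\tau,r^2t)$ and the norm $\|\xi\|_\varpi=|z|+|\tau|^{1/\varpi}+|t|^{1/2}$. We write $v\in\Cc(\beta,\varpi)$ if there are polynomials $P_X$ such that
\[
|v\circ\Theta_X-P_X|\le C\|\xi\|_\varpi^\beta\qquad\text{for }\|\xi\|_\varpi\le r_0.
\]
Here $C$, $r_0$, and the degree and coefficients of $P_X$ are locally uniform in $X$. By \eqref{eq:C1}, $v\in\Cc(1+\alpha,2)$ with $P_X=A_X$, and $q$ is H\"older continuous.

We also need the charts at nearby points to be compatible:
\begin{itemize}
\item[$(T_\varpi)$] if $X'=\Theta_X(\xi_0)$ and $\|\xi_0\|_\varpi\le r$, then the polynomial map $\delta_r^{-1}\Theta_{X'}^{-1}\Theta_X\delta_r$ has bounded coefficients.
\end{itemize}
If $n\ge2$, then $\Theta_X^{-1}\Theta_{X'}$ is a chart of the same form. It is centered at $\xi_0$, with height $v(X')-v(X)=O(r)$. If $n=1$ and $\xi_0=(y_1,\tau_1,t_1)$, then
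\begin{equation}\label{eq:trans}
\Theta_X^{-1}\Theta_{X'}(y,\tau,t)=\big(y_1+y,\ \tau_1+\tau+v'y+\tfrac{q'}2y^2,\ t_1+t\big),
\end{equation}
where $v'=v(X')-A_X(\xi_0)$ and $q'=q(X')-q(X)$. The inverse maps have the same form. So $(T_2)$ holds for all $n$.

\begin{lemma}\label{lem:holder}
Assume $(T_\varpi)$ and $v\in\Cc(\beta,\varpi)$, with $\beta\ge1$. Then, for small $r$, the functions
\[
w_r=r^{-\beta}(v\circ\Theta_X-P_X)\circ\delta_r
\]
are bounded in $C^{1/3}$ on each bounded set, locally uniformly in $X$.
\end{lemma}
\begin{proof}
They are bounded by assumption. Given $\xi_0$, let $X'=\Theta_X(\delta_r\xi_0)$ and $\Psi=\delta_r^{-1}\Theta_{X'}^{-1}\Theta_X\delta_r$, so that $\Psi(\xi_0)=0$. The polynomial
\[
Q=r^{-\beta}(P_{X'}\circ\delta_r\circ\Psi-P_X\circ\delta_r)
\]
has bounded degree. It satisfies $|w_r-Q|\le C\|\Psi(\xi)\|_\varpi^\beta\le C|\xi-\xi_0|^{1/3}$. So $Q$ is uniformly bounded, and hence uniformly Lipschitz. The claim follows.
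\end{proof}

\subsection{Second order expansion in $\He^1$}
\begin{lemma}\label{lem:second}
Let $n=1$ and let $\alpha$ be close enough to $1$. Then $(T_3)$ holds, and $v\in\Cc(\beta_0,3)$ for some $\beta_0\in(2,3)$, with
\[
P_X=A_X+P_X^0,\qquad P^0_X=-V\Big(t+\frac{y^2}{2a(q)}\Big).
\]
The number $V=V(X)$ lies locally in a compact subset of $(0,\infty)$.
\end{lemma}
\begin{proof}
\textbf{Step 1: approximation.} Let $\beta=1+\alpha\ge7/4$ and $F=v\circ\Theta_X-A_X$. Set
\[
\hat w(y,\tau,t)=r^{-\beta}F(ry,r^{5/2}\tau,r^2t).
\]
By Lemma \ref{lem:holder} with $\varpi=2$, the function $\hat w$ is bounded in $C^{1/3}$. Its oscillation in $\tau\in[-1,1]$ is at most $Cr^{1/6}$. For small $r$, the extrema in
\[
w^+(y,t)=\max_{|\tau|\le1}\big(\hat w-r^{1/7}\tau^2\big),\qquad w^-(y,t)=\min_{|\tau|\le1}\big(\hat w+r^{1/7}\tau^2\big)
\]
are therefore attained at interior points. Moreover, $|w^\pm-\hat w(\cdot,0,\cdot)|\le r^{1/7}$.

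By \eqref{eq:H1}, $\hat w$ is a viscosity solution of
\[
\de_t\hat w=a(q+r^{\beta-1}\hat Y\hat w)\,\hat Y^2\hat w,\qquad\hat Y=\de_y+r^{\beta-3/2}\hat w\,\de_\tau.
\]
If $\psi(y,t)$ touches $w^+$ from above, then $\psi+r^{1/7}\tau^2$ touches $\hat w$ from above. If also $|\psi|_2\le r^{-1/20}$, we deduce that
\[
\de_t\psi-a(q)\de_y^2\psi\le Cr^{1/4-1/10}\le r^{1/20}.
\]
The symmetric statement holds for $w^-$. Lemma \ref{lem:approx}(i) now gives solutions $h_r(y,t)$ of $\de_th=a(q)\de_y^2h$ such that
\[
|F-h_r|\le Cr^{\beta+\sigma_1}\qquad\text{for }\|\xi\|_{5/2}\le cr.
\]
Here $\sigma_1\in(0,1/6]$ does not depend on $\beta$.

\textbf{Step 2: the expansion.} Choose $\beta=2-\sigma_1/2$ and $\beta_0=2+\sigma_1/2$. Apply Lemma \ref{lem:approx}(ii) to $F(\cdot,0,\cdot)$, and use the bound on the oscillation in $\tau$. We get
\begin{equation}\label{eq:52}
|F-P_X^0|\le C\|\xi\|_{5/2}^{\beta_0}
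\end{equation}
for a bounded polynomial solution $P_X^0(y,t)$ of degree at most two. Since $F=O(\|\xi\|_2^\beta)$, it is homogeneous of degree two, so it has the stated form. By \eqref{eq:speed}, $V\ge c$. As $\|\xi\|_{5/2}\le\|\xi\|_3$ near the origin, $v\in\Cc(\beta_0,3)$.

\textbf{Step 3: proof of $(T_3)$.} In view of \eqref{eq:trans}, we need $v'=O(r^2)$ and $q'=O(r)$ when $\|\xi_0\|_3\le r$. The first bound follows from \eqref{eq:52}. For the second, we know that $q'=O(r^\alpha)$. So $\xi_*=\Theta_X^{-1}\Theta_{X'}(r,0,0)$ satisfies $\|\xi_*\|_{5/2}\le Cr$. Using \eqref{eq:52} at $X$ and then at $X'$, we find
\[
O(r^2)=F(\xi_*)=v'+q'r+O(r^2).
\]
Thus $q'=O(r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
If $n\ge2$, set $b=1$, $\varpi=2$ and $\beta_0=1+\alpha$. If $n=1$, set $b=2$ and $\varpi=3$, and take $\beta_0$ from Lemma \ref{lem:second}. In both cases $(T_\varpi)$ holds, $v\in\Cc(\beta_0,\varpi)$ and $\beta_0>b$.

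\textbf{Step 1: the linearized operator.} If $n\ge2$, let $A=q\cdot z$ and
\[
\Lc_X=\de_t-\sum_{i,j}a^{ij}(q)Z_i^AZ_j^A.
\]
This is the heat operator of the subgroup $\{x_1=q\cdot z\}$, written in the coordinates $\xi$. That subgroup is a rotated copy of the Carnot group $\R\times\He^{n-1}$.

If $n=1$, let
\[
\Lc_X=\de_t-a(q)(\de_y+P_X^0\de_\tau)^2.
\]
In the variable $\tau'=\tau+V\big(ty+y^3/(6a(q))\big)$, this is $\de_t+Vy\de_{\tau'}-a(q)\de_y^2$. Since $V$ is positive, it is the Kolmogorov operator after rescaling $y$ and $\tau'$. So Lemma \ref{lem:approx} applies to $\Lc_X$ in both cases, locally uniformly in $X$.

Let $P$ be a polynomial with bounded degree and coefficients, which agrees with $P_X$ up to degree $b$. Let $\beta>b$, and let $\xi$ range in a bounded set. We claim that, where $|\psi|_2\le r^{b-\beta}$,
\begin{equation}\label{eq:lin}
r^{2-\beta}\Big(\F_X[P+r^\beta\psi\circ\delta_r^{-1}]-\F_X[P]\Big)\circ\delta_r=\Lc_X\psi+O\big(r|\psi|_2+r^{\beta-b}|\psi|_2^2\big).
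\end{equation}
To see this, let $\tilde\phi=r^{-1}(\phi-v(X))\circ\delta_r$ if $n\ge2$, and $\tilde\phi=r^{-2}(\phi-A_X)\circ\delta_r$ if $n=1$. Then $r^{2-b}\F_X[\phi]\circ\delta_r$ equals, respectively,
\[
\F[\tilde\phi]\qquad\text{or}\qquad\de_t\tilde\phi-a(q+r\tilde Y\tilde\phi)\tilde Y^2\tilde\phi,\quad\text{where }\tilde Y=\de_y+\tilde\phi\,\de_\tau.
\]
Both expressions are smooth functions of $r$, $q$, $\xi$ and the $2$-jet of $\tilde\phi$. The rescaled polynomial $\tilde P$ is $A+O(r)$ or $P_X^0+O(r)$, and it is perturbed by $r^{\beta-b}\psi$. The linearization at $r=0$, around $A$ or $P^0_X$, is $\Lc_X$, because these two functions do not depend on $\tau$. So \eqref{eq:lin} is Taylor's formula.

\textbf{Step 2: correcting the polynomial.} Assume that $v\in\Cc(\beta,\varpi)$ for a non-integer $\beta\ge\beta_0$. We claim that $P_X$ can be chosen so that
\begin{equation}\label{eq:defect}
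\F_X[P_X]=O(\|\xi\|_\varpi^{\beta-1}).
\end{equation}
Let $g_j$ be the homogeneous terms in the Taylor expansion of $\F_X[P_X]$ at $0$. Suppose that the first non-zero one has degree $j<\beta-2$. Then $g_j$ has a strict sign on some closed Euclidean ball. The functions $w_r$ of Lemma \ref{lem:holder} are bounded. So they can be touched inside this ball, from above and from below, by paraboloids with bounded coefficients. At one of the two contact points, \eqref{eq:lin} and the equation give $r^j\le Cr^{\beta-2}$, which is false for small $r$.

It remains to remove $g_j$ for $j=\lceil\beta\rceil-2$. Write $\Lc_X=\de_t-\mathcal B$ and $I=\int_0^t$, and set
\[
P'=-\sum_{i\ge0}(I\mathcal B)^iIg_j.
\]
The sum is finite, because $I\mathcal B$ preserves the degree and raises the order of vanishing in $t$. The polynomial $P'$ is homogeneous of degree $\lceil\beta\rceil$, and $\Lc_XP'=-g_j$. By \eqref{eq:lin}, applied with exponent $\lceil\beta\rceil$ and $\psi=P'$, the Taylor expansion of $\F_X[P_X+P']$ vanishes up to degree $j$. Replacing $P_X$ by $P_X+P'$ gives \eqref{eq:defect}.

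\textbf{Step 3: gain of regularity.} Let $\sigma_0=\min\{1,\beta_0-b\}$ and $\lambda=r^{\sigma_0/4}$. By \eqref{eq:lin}, \eqref{eq:defect} and Lemma \ref{lem:holder}, for small $r$ the hypotheses of Lemma \ref{lem:approx}(i) hold with $w=w^\pm=w_r$. So $v\circ\Theta_X-P_X$ is within $Cr^{\beta+\sigma_2}$ of a solution of $\Lc_Xh=0$ at every small scale $r$. Here $\sigma_2=\sigma\sigma_0/4$ does not depend on $\beta$. By Lemma \ref{lem:approx}(ii), $v\in\Cc(\beta',\varpi)$ for every non-integer $\beta'\le\beta+\sigma_2$.

By induction, $v\in\Cc(\beta,\varpi)$ for all $\beta$. Since $\|\xi\|_\varpi\le C|\xi|^{1/3}$ near the origin, $v$ has locally uniform polynomial approximations of every Euclidean order. By the converse of Taylor's theorem, $v$ is smooth.\qed

\begin{proof}[Proof of Corollary \ref{cor:ae}]
Let $u$ be differentiable at $p$, with $\nabla u(p)\neq0$, and let $\nu=-\nabla u(p)/|\nabla u(p)|$. Then, uniformly in $B_1$,
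\[
r\,u_{p,r}\to-|\nabla u(p)|\,\ell_\nu\qquad\text{as }r\to0.
\]
So, for every $\eps>0$, the function $u_{p,r}$ is $(\eps,\nu)$-flat when $r$ is small. By Remark \ref{rk:scaling}, it is $L$-pinched with $L$ independent of $r$.

Theorems \ref{thm:C1} and \ref{thm:smooth} therefore apply in a neighborhood of $p$, say with $\alpha=1/2$. Around each point of this neighborhood the rescalings become arbitrarily flat, so every $\alpha<1$ is allowed locally. Let $\mathcal R$ be the union of these neighborhoods. It has full measure, by Rademacher's theorem and Definition \ref{def:at}(b). The assertion on almost every level set follows from the Euclidean coarea formula.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:exist}}\label{app:exist}

We use the elliptic regularization of Evans and Spruck \cite{ES1}, combined with a Riemannian approximation as in \cite{CC}. Complete an orthonormal basis $X_1,\dots,X_m$ of $V_1$ to a basis $X_1,\dots,X_N$ of the Lie algebra. Let $X_i^\eps=X_i$ for $i\le m$ and $X_i^\eps=\eps X_i$ for $i>m$, and let $\nabla_\eps=(X_1^\eps,\dots,X_N^\eps)$. Set
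\[
\A^\eps\phi=\sum_{i,j}(\delta_{ij}-\eta_i\eta_j)X_i^\eps X_j^\eps\phi,\qquad\eta=\frac{\nabla_\eps\phi}{\sqrt{\eps^2+|\nabla_\eps\phi|^2}}.
\]

\textbf{Step 1: a priori bounds.} Let $u$ be a classical solution of $-\A^\eps u=s\in[0,1]$ in $\Omega$, with $u=0$ on $\de\Omega$. The function $C-|\pi(p)|^2/(2(m-1))$ is a supersolution, so $0\le u\le C$.

By strict mean convexity and compactness, there are $c,d_0>0$ such that $-\A^\eps(M\gamma)\ge cM$ in $\{0<\gamma<d_0\}$, for all $M\ge1$ and all small $\eps$. Indeed, as $\eps\to0$ and $p\to\de\Omega$, the first $m$ components of $\eta$ accumulate only at admissible vectors. Taking $M$ large, we get $u\le C\operatorname{dist}(\cdot,\de\Omega)$.

The equation is left-invariant. So we may compare $u(g\,\cdot)$ with $u$ on $\Omega\cap g^{-1}\Omega$, and we find $|u(gp)-u(p)|\le C|g|$ for small $g$. Thus $u$ is Lipschitz, uniformly in $s$ and $\eps$.

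For fixed $\eps$, the estimate \cite[Theorem 13.7]{GT}, Schauder theory and the method of continuity now give a smooth solution $u_\eps$ for $s=1$. Along a sequence $\eps\to0$, we have $u_\eps\to u$ uniformly. Condition (a) of Definition \ref{def:at} follows by passing to the limit at the extrema of $u_\eps-\phi$.

\textbf{Step 2: condition (b).} Let $J_\eps=(\eps^2+|\nabla_\eps u_\eps|^2)^{1/2}$ and $\n_\eps=\nabla_\eps u_\eps/J_\eps$. The fields $X_i$ are divergence-free, so
\begin{equation}\label{eq:weak}
\int\ip{\n_\eps}{\nabla_\eps\phi}=\int\frac\phi{J_\eps}
\end{equation}
for every Lipschitz $\phi$ with compact support. In particular, $1/J_\eps$ is locally bounded in $L^1$. Let $\n$ be a weak-$*$ limit of the first $m$ components of $\n_\eps$.

Fix such a $\phi\ge0$, and test \eqref{eq:weak} with $\phi(u_\eps-u)$. Since $J_\eps-\eps\le\ip{\n_\eps}{\nabla_\eps u_\eps}\le J_\eps$, we obtain
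\[
\lim\int\phi J_\eps=\int\phi\ip{\n}{\nabla u}\le\int\phi|\nabla u|\le\liminf\int\phi J_\eps.
\]
Hence $\ip\n{\nabla u}=|\nabla u|$ a.e., and $J_\eps\rightharpoonup|\nabla u|$ weakly-$*$. Finally, insert $1/J_\eps\ge2g-g^2J_\eps$ in \eqref{eq:weak}, with $g=\min\{M,1/|\nabla u|\}$. Letting $\eps\to0$ and then $M\to\infty$ gives (b).\qed

\section{Proof of Lemma \ref{lem:approx}}\label{app:approx}

\textbf{Part (i).} Let $d\in(0,1)$ be small. By extension and mollification there is a smooth $f$ with $|f-w|\le Cd^{1/3}$ and $|f|_2\le Cd^{-2}$ on $\overline\D$. Let $h$ be the solution with boundary values $f$.

For $\Lambda$ large, the functions $b_\pm=1-e^{-\Lambda\varrho_\pm}$ satisfy
\[
\Lc b_\pm=\Lambda e^{-\Lambda\varrho_\pm}\Big(\Lc\varrho_\pm+\Lambda\sum_{j\ge1}(Z_j\varrho_\pm)^2\Big)\ge c>0\qquad\text{in }\D.
\]
Using them as barriers, we get $|h-f|\le Cd^{-2}\varrho$. So $|h-w|\le Cd^{1/3}$ on $\{\varrho\le d^3\}$. On $\{\varrho\ge d^3\}$, Lemma \ref{lem:linear} gives $|h|_2\le Cd^{-N}$ for some $N\ge1$ depending only on $\Lc$.

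We may assume that $\lambda$ is small. Choose $d=C'\lambda^{1/N}$ with $C'$ large. Then $w^+-h-\lambda(1-y^2)$ has no local maximum in $\{\varrho>d^3\}$. Otherwise we would obtain a test function with $|\psi|_2\le1/\lambda$ and $\Lc\psi=2\lambda$. Hence $w-h\le Cd^{1/3}+3\lambda$ in $\D$. The lower bound is symmetric, and (i) holds with $\sigma=1/(3N)$.

\textbf{Part (ii).} Let $r_j=2^{-j}r_0$ and $k=\lfloor\beta\rfloor$. Set $g_0=h_{r_0}$ and $g_j=h_{r_j}-h_{r_{j-1}}$ for $j\ge1$. Then $\Lc g_j=0$ and $|g_j|\le Cr_j^\beta$ in $\delta_{r_j}\D$.

Let $T_j$ be the Taylor polynomial of $g_j$ of degree $k$. By homogeneity, $\Lc T_j=0$. By the interior estimates, its coefficients of degree $i$ are at most $Cr_j^{\beta-i}$, and
\[
|g_j-T_j|\le Cr_j^{\beta-k-1}\|\xi\|^{k+1}\qquad\text{in }\delta_{r_j}\D.
\]
So $P=\sum_jT_j$ converges. For $\xi\in\delta_{r_J}\D\setminus\delta_{r_{J+1}}\D$, we have $\|\xi\|\simeq r_J$ and
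\[
|F-P|\le|F-h_{r_J}|+\sum_{j\le J}|g_j-T_j|+\sum_{j>J}|T_j|\le Cr_J^\beta,
\]
because $k<\beta<k+1$. Letting $J\to\infty$ also gives $F(0)=P(0)$.\qed

\end{document}
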